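# The Random Offerer Is Approximately Efficient in Every Bilateral Trade Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

The random-offerer mechanism flips a coin and lets the winner dictate the terms of trade. It uses no knowledge of the prior, and for a single item it obtains a constant fraction of the first-best gains from trade (GFT). Rubinstein, Tan and Zhou [RTZ26] extended this guarantee, with fraction $1/44$, to an XOS buyer and an additive seller over independent items.

We show that no assumption on the preferences is needed. Let two parties with independent private types negotiate over any finite set of outcomes, with arbitrary complementarities and arbitrary correlation across items. Let the offerer, who already knows her type, propose any mechanism. Then equilibria exist, and **every equilibrium obtains at least a $1/e$ fraction of the first-best GFT**. The bound uses no equilibrium refinement and survives preliminary negotiation between the parties. The only earlier constant guarantee at this generality requires a designer who knows the prior.

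We also treat multidimensional markets with many buyers and many sellers. There, the mechanism that is optimal for either side can always be implemented truthfully and without a deficit, and letting a random side offer again yields $1/e$. Finally, for subadditive preferences, posted prices and entry fees yield $1/29$ as soon as one of the two parties has independent items.

## 1 Introduction

A buyer and a seller must agree on a deal with many dimensions, and neither knows the other's preferences. The *random-offerer* rule settles the matter by a coin flip: the winner names the terms, and the loser takes them or leaves them. Full efficiency is impossible even for one item [MS83], but for one item this rule obtains a constant fraction of the first-best GFT [DMSW22].

Rubinstein, Tan and Zhou [RTZ26] carried this guarantee to XOS valuations over independent items. Three obstacles separate their results from a general theorem.

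- **Arbitrary preferences.** Their analysis approximates the offerer's profit by simple menus, which requires independent items and no complements. With correlated items, no menu of bounded size approximates even the revenue from one additive buyer [HN19].

- **An informed offerer.** For one item the best proposal is a price, and the responder's beliefs do not matter. In higher dimensions the offerer may profit from keeping her type hidden. Her proposal is then a signal, and its value depends on what the responder infers. Such games [Mye83, MT90] are usually analyzed by selecting one equilibrium among many.

- **Several agents on one side.** Many buyers can make an offer only through a "lawyer" who maximizes their total profit. Against a multidimensional seller, sharing that profit by VCG payments can create a deficit [RTZ26].

Very recently, Bergemann, Cai, Wang, Wu and Xu [BCWWX26] proved that in general multidimensional markets *some* mechanism obtains half of the first best. That mechanism solves a linear program built from the prior. Their theorem does not say what happens when the design is left to a privately informed party. We answer this question and overcome all three obstacles.

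### 1.1 Our Results

Throughout, types are independent across agents and have finite support. Our main result assumes nothing else about the preferences.

**Theorem (Informal).** *In every bilateral trade problem, the random-offerer game has an equilibrium, and every equilibrium obtains at least a $1/e$ fraction of the first-best GFT. The guarantee continues to hold if the parties negotiate beforehand, provided that each of them can insist on the coin flip.*

The fraction $1/e$ matches the best guarantee in the literature for a single item [BWZ26]. The proof also shows that the offerer loses nothing by learning her type before she proposes: in every equilibrium, her expected payoff equals her optimal profit under ex-ante commitment.

**Extension to markets.** Our second result concerns the markets of [BCWWX26], which have many multidimensional agents on both sides.

**Theorem (Informal).** *In every multidimensional two-sided market, the allocation that maximizes the profit of one side can be implemented with Bayesian incentive compatibility, interim individual rationality and no expected deficit. Truthfulness is a dominant strategy for that side. Choosing the side by a fair coin obtains at least a $1/e$ fraction of the first-best GFT.*

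The lawyer therefore need not be restricted. For many buyers and one additive seller, this replaces the fraction $1/1033$ of [RTZ26] by $1/e$, for arbitrary valuations. The constant cannot be improved for this mechanism, already in single-dimensional markets [BWZ26]. Unlike our bilateral mechanism, this one uses the prior, and its ratio is below the $1/2$ of [BCWWX26].

**Posted menus.** The general theorem lets the offerer propose elaborate mechanisms. Simple ones suffice well beyond the setting of [RTZ26].

**Theorem (Informal).** *Suppose that values are subadditive, costs are superadditive, and at least one party has independent items. Then the random offerer obtains at least a $1/29$ fraction of the first-best GFT using only posted item prices and entry fees.*

### 1.2 Related Work

**The random offerer.** Brustle et al. [BCWZ17] compared the random offerer with the second best. Deng et al. [DMSW22] gave the first constant guarantee against the first best, and [Fei22, Jo26] improved the constant. Babaioff et al. [BRTW26] extended the guarantee to single-dimensional matching markets. Bei, Wu and Zhou [BWZ26] proved that the exact ratio in those markets is $1/e$. Their proof contracts buyer and seller quantiles by the factors $e^{-\theta}$ and $e^{-(1-\theta)}$ and integrates with the weights $1-\theta$ and $\theta$. We use the same factors and weights, with optimal transport in place of quantiles.

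**Multidimensional markets.** Cai et al. [CGMZ21] approximated the second best for one constrained-additive buyer, and [RTZ26] gave the constant guarantees described above. The second best is at least half of the first best for one item [LQRW26], in matching markets [BLWZ26, LQW26], and in multidimensional markets [BCWWX26]. The last result implies a $1/4$ guarantee for a random offerer who commits to her proposal *before* learning her type. Our proof does not use it.

**Informed principals.** Our proposal game is the mechanism-selection game of Myerson [Mye83] and Maskin and Tirole [MT90]. Mylovanov and Tröger [MyT14] showed that, with private values and transferable utility, an ex-ante optimal mechanism is an equilibrium outcome and is selected by a refinement. Our existence proof is a version of their result. Maskin and Tirole rule out other equilibria under a sorting condition, using proposals that elicit the agent's beliefs. Our use of side bets is in the same spirit and needs no such condition. Pęski [Pes22] studies alternating offers of mechanisms.

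**Techniques.** Matching types to surrogates is due to [HKM11, BH11], and our virtual values come from the duality framework of [CDW21]. Discounting prices to tolerate small incentive errors is an idea attributed to Nisan in [CHK07]. Section 7 follows the core–tail approach of [RW18, RTZ26].

## 2 Preliminaries

**Markets.** We use the model of [BCWWX26]. There is a finite set $L$ of possible trades, each between one buyer and one seller. Let $L_i$ be the set of trades that involve agent $i$. The feasible sets of trades form a nonempty downward-closed family $\mathcal F\subseteq 2^L$.

Buyer $i$ has a type $v_i\in\mathbb R^{L_i}$ drawn from $f_i$, and seller $j$ has a type $c_j\in\mathbb R^{L_j}$ drawn from $g_j$. These distributions have finite support and are independent across agents. The coordinates of one type may be arbitrarily correlated. We write $v_\ell$ and $c_\ell$ for the value and cost of trade $\ell$. Utilities are quasilinear and additive over executed trades. The first best is

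$$\mathrm{FB}=\mathbb E\Big[\max_{X\in\mathcal F}\sum_{\ell\in X}(v_\ell-c_\ell)\Big].$$

Two special cases explain the scope of the model.

- **Bilateral trade with arbitrary preferences.** There is one buyer and one seller. Each outcome other than no trade, such as a nonempty bundle, is a trade, and at most one trade is executed.
- **Many buyers and one additive seller.** A trade is a buyer together with a bundle. A set of trades is feasible if its buyers are distinct and its bundles are disjoint. The buyers' valuations are arbitrary.

Values, costs and payments may have either sign. The map $(v,c)\mapsto(-c,-v)$ therefore exchanges the two sides, and we prove most statements for one side only.

**Mechanism notation.** A direct mechanism maps reports to payments and to a lottery over $\mathcal F$, whose vector of marginals we denote by $x$. Let $y_i(v)\in[0,1]^{L_i}$ and $p_i(v)$ be buyer $i$'s expected allocation and payment when he reports $v$ and the others are truthful. The mechanism is *Bayesian incentive compatible* (BIC) and *interim individually rational* (IIR) for him if

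$$v\cdot y_i(v)-p_i(v)\ \ge\ \max\{0,\ v\cdot y_i(v')-p_i(v')\}\qquad\text{for all types } v,v'. \tag{2.1}$$

The definitions for sellers are symmetric. A mechanism is *ex-ante weakly budget balanced* (WBB) if the buyers' expected payments cover the sellers' expected receipts.

**Definition 2.1 (One-sided profits).** $\Pi_S$ is the maximum of the expected buyer payments minus the expected seller costs, over mechanisms that are BIC and IIR for the buyers when the sellers report truthfully. Symmetrically, $\Pi_B$ is the maximum of the expected buyer values minus the expected seller receipts, over mechanisms that are BIC and IIR for the sellers.

Both maxima are values of feasible, bounded linear programs. Neither program imposes incentive constraints on the side whose profit is maximized.

**Definition 2.2 (Random-offerer game).** A buyer and a seller learn their types, and a public fair coin names one of them the offerer.

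1. The offerer publishes a *proposal*. It lists finitely many messages for herself and finitely many options for the responder. For each message and option, it specifies a lottery over outcomes and a payment between the two parties. The responder always has the further option of declining, which gives no trade and no payment.
2. The offerer chooses a message and the responder chooses an option, simultaneously. The specified deal is executed.

A posted menu is a proposal with one message. We consider strategies that randomize over finitely many proposals. An *equilibrium* is a strategy profile with the following two properties.

- **(E1)** No type of either party gains by changing strategy.
- **(E2)** After every proposal, every option that the responder may choose is optimal against some belief about the offerer's message.

Every perfect Bayesian equilibrium has these properties. Off the equilibrium path, the beliefs in (E2) are unrestricted.

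### 2.1 Virtual Values

We need one consequence of linear programming duality, in the form introduced by [CDW21].

**Lemma 2.3.** *There are functions $\varphi_i:\operatorname{supp}f_i\to\mathbb R^{L_i}$ with the following properties, where $\varphi_\ell$ denotes the coordinate of $\varphi_i(v_i)$ at a trade $\ell\in L_i$.*

*(a) Any functions $y_i,p_i$ that satisfy (2.1) obey $\mathbb E[p_i(v_i)]\le\mathbb E[\varphi_i(v_i)\cdot y_i(v_i)]$.*

*(b) $\Pi_S=\mathbb E[\Phi]$, where $\Phi=\max_{X\in\mathcal F}\sum_{\ell\in X}(\varphi_\ell-c_\ell)$.*

*(c) A mechanism that attains $\Pi_S$ always selects a maximizer in the definition of $\Phi$, and it satisfies (a) with equality for every buyer.*

*Proof.* Attach optimal nonnegative Lagrange multipliers to the constraints (2.1). Let $\sigma_i$ be the sum of buyer $i$'s constraint slacks, weighted by these multipliers. By strong duality, $\Pi_S$ is the maximum of

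$$\sum_i\big(\mathbb E[p_i]+\sigma_i\big)-\mathbb E[c\cdot x]$$

over feasible allocation rules and unrestricted payments.

This maximum is finite, so the payments cancel. Hence $\mathbb E[p_i]+\sigma_i$ is a linear function of $y_i$ alone, which we write as $\mathbb E[\varphi_i\cdot y_i]$. Part (a) follows because $\sigma_i\ge0$ under (2.1). Maximizing separately at each type profile gives (b). For an optimal mechanism,

$$\Pi_S=\sum_i\mathbb E[p_i]-\mathbb E[c\cdot x]\le\mathbb E[(\varphi-c)\cdot x]\le\mathbb E[\Phi]=\Pi_S .$$

Both inequalities are therefore tight, which proves (c). ∎

## 3 Technical Overview

The proof has three steps, one for each obstacle in the introduction.

**Step 1: Quotas in place of quantiles.** In one dimension, an offerer raises her profit by serving only the top $\alpha$ fraction of responders. Multidimensional types have no such order. We instead let types compete for *surrogates*, which are reports to the efficient allocation rule, and we supply only an $\alpha$ fraction of each surrogate.

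Market-clearing prices make this competition truthful. The resulting value is a concave function $V(\alpha)$, and the revenue is $\alpha V'(\alpha)$. Together with a similar cost curve $C(\beta)$ for the sellers, this reduces the whole market to two functions of one variable. Integrating along $\alpha\beta=1/e$ gives $\Pi_S+\Pi_B\ge(2/e)\,\mathrm{FB}$.

**Step 2: A proposal that works against every belief.** The mechanism that attains $\Pi_S$ is truthful for the buyer only if he believes that the seller's report follows the prior. After an unexpected proposal he may believe something else.

The seller therefore adds side bets on her own report, priced in her favor under the prior. A buyer whose belief is far from the prior finds some bet attractive, and he loses on average. A buyer whose belief is close to the prior behaves almost as intended. Either way the seller earns nearly $\Pi_S$, averaged over her types. This proposal is always available as a deviation, so it bounds her payoff in every equilibrium.

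**Step 3: Holding virtual values fixed.** The deficit in [RTZ26] arises because the lawyer redesigns the offer when he computes what the others would earn without one client. We keep the responders' virtual values fixed in this computation. Virtual values are additive over trades, so removing one client never hurts the others, and the deficit disappears.

## 4 Covering the First Best by One-Sided Profits

This section proves the inequality behind our first two theorems.

**Theorem 4.1.** *In every market, $\frac12(\Pi_S+\Pi_B)\ge\frac1e\,\mathrm{FB}$.*

Section 4.1 defines the value and cost curves. Section 4.2 turns them into mechanisms, and Section 4.3 averages the resulting profits.

### 4.1 The Value and Cost Curves

Fix a rule $X^*$ that selects an efficient feasible set at each type profile. Let $y_i^*(w)$ be agent $i$'s expected allocation under $X^*$ when her type is $w$. For a buyer $i$ and $\alpha\in[0,1]$, define

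$$V_i(\alpha)=\max_{\pi\ge0}\Big\{\sum_{v,w}\pi(v,w)\,v\cdot y_i^*(w)\ :\ \sum_w\pi(v,w)\le f_i(v)\ \ \forall v,\quad \sum_v\pi(v,w)=\alpha f_i(w)\ \ \forall w\Big\}.$$

We call $w$ a *surrogate* for the true type $v$. The dual program is

$$V_i(\alpha)=\min_{U\ge0,\ P}\Big\{\sum_vf_i(v)U(v)+\alpha\sum_wf_i(w)P(w)\ :\ U(v)+P(w)\ge v\cdot y_i^*(w)\ \ \forall v,w\Big\}. \tag{4.1}$$

The function $V_i$ is continuous, concave and piecewise linear. An optimal dual solution at $\alpha$ defines an affine upper bound on $V_i$ that is tight at $\alpha$. Therefore, at each $\alpha\in(0,1)$ where $V_i$ is differentiable,

$$\sum_wf_i(w)P(w)=V_i'(\alpha). \tag{4.2}$$

For a seller $j$, define $C_j(\beta)$ by the same program with $g_j$ and $\beta$, minimizing cost instead of maximizing value. Put $V=\sum_iV_i$ and $C=\sum_jC_j$. With quota $1$, it is feasible to match every type to itself. Hence

$$V(1)-C(1)\ge\mathrm{FB}. \tag{4.3}$$

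### 4.2 Quota Mechanisms

**Definition 4.2 (Quota mechanism).** Fix $\alpha,\beta\in(0,1)$ and optimal solutions of the programs above.

1. A buyer $i$ who reports $v$ becomes *active* with surrogate $w$ with probability $\pi(v,w)/f_i(v)$. With the remaining probability he is inactive, and his surrogate is drawn from $f_i$. Sellers are treated in the same way with quota $\beta$. All draws are independent.
2. Apply $X^*$ to the profile of surrogates. Execute each selected trade whose buyer and seller are both active.

The executed set is feasible because $\mathcal F$ is downward closed.

**Lemma 4.3.** *For all $\alpha,\beta\in(0,1)$ outside a finite set of values,*

$$\Pi_S\ge\alpha\beta\,V'(\alpha)-\alpha\,C(\beta),\qquad \Pi_B\ge\beta\,V(\alpha)-\alpha\beta\,C'(\beta).$$

*Proof.* Under truthful reporting, buyer $i$ is active with surrogate $w$ with probability $\alpha f_i(w)$. He is inactive with surrogate $w$ with probability $(1-\alpha)f_i(w)$. So his surrogate follows the prior and is independent of whether he is active. The same holds for every agent, and different agents are independent.

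Consequently, an active buyer with surrogate $w$ receives the expected allocation $\beta y_i^*(w)$. Charge him $\beta P(w)$, where $(U,P)$ is optimal in his program (4.1). Charge an inactive buyer nothing.

Let $v$ be his true type. By dual feasibility, being active with any surrogate gives him utility at most $\beta U(v)$. Being inactive gives him $0\le\beta U(v)$. By complementary slackness, truthful reporting gives him exactly $\beta U(v)$. Indeed, $\pi(v,w)>0$ only if the constraint for $(v,w)$ is tight, and he is inactive with positive probability only if $U(v)=0$. The mechanism is therefore BIC and IIR for him.

By (4.2), the buyers pay $\alpha\beta V'(\alpha)$ in expectation. An active seller $j$ with surrogate $w$ supplies $\alpha y_j^*(w)$ in expectation, so the expected total cost is $\alpha C(\beta)$. This proves the first inequality, and the second is symmetric. ∎

### 4.3 Putting Everything Together

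*Proof of Theorem 4.1.* For $\theta\in[0,1]$, let $a(\theta)=e^\theta V(e^{-\theta})$ and $b(\theta)=e^\theta C(e^{-\theta})$. Both functions are continuous and piecewise smooth. Outside finitely many points,

$$V'(e^{-\theta})=a(\theta)-a'(\theta),\qquad C'(e^{-\theta})=b(\theta)-b'(\theta).$$

Apply Lemma 4.3 with $\alpha=e^{-\theta}$ and $\beta=e^{-(1-\theta)}$, and divide by $\alpha\beta=1/e$. This gives

$$e\,\Pi_S\ge a(\theta)-a'(\theta)-b(1-\theta),\qquad e\,\Pi_B\ge a(\theta)-b(1-\theta)+b'(1-\theta).$$

Multiply the first inequality by $1-\theta$ and the second by $\theta$, add them, and integrate over $[0,1]$. After substituting $\theta\mapsto1-\theta$ in the terms that involve $b$, we obtain

$$\frac e2(\Pi_S+\Pi_B)\ge\int_0^1\big[a(\theta)-(1-\theta)a'(\theta)\big]d\theta-\int_0^1\big[b(\theta)-(1-\theta)b'(\theta)\big]d\theta .$$

The two integrands are the derivatives of $-(1-\theta)a(\theta)$ and $-(1-\theta)b(\theta)$. So the right side equals $a(0)-b(0)=V(1)-C(1)$, which is at least $\mathrm{FB}$ by (4.3). ∎

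## 5 The Random Offerer in Bilateral Trade

We now prove the main result. There is one buyer and one seller, and at most one trade is executed. We drop the agent subscripts.

**Theorem 5.1.** *In every bilateral trade problem, the random-offerer game has a perfect Bayesian equilibrium. In every equilibrium, the seller's expected utility when she offers is exactly $\Pi_S$, and the buyer's expected utility when he offers is exactly $\Pi_B$. Every equilibrium outcome is BIC, IIR and ex-post strongly budget balanced, and its expected GFT is at least $\mathrm{FB}/e$.*

Section 5.1 constructs the deviation that protects the offerer. Section 5.2 proves existence, and Section 5.3 completes the proof. Throughout, $T$ is the support of $g$, and $(x,p)$ is a mechanism that attains $\Pi_S$. We take the payment $p(v)$ to depend only on the buyer's report, and we write $y(v)=\mathbb E_c[x(v,c)]$.

### 5.1 A Proposal That Works Against Every Belief

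Let $r(v)=p(v)-\mathbb E_c[c\cdot x(v,c)]$ be the seller's average profit from the report $v$. Then $\mathbb E_v[r(v)]=\Pi_S$.

**Lemma 5.2.** *For every $\varepsilon>0$ there is a proposal with message set $T$ that has the following property. Suppose that a buyer of type $v$ chooses an option that is optimal against some belief about the message. If the seller sends her true type, then her utility from that option, averaged over $c\sim g$, is at least $r(v)-\varepsilon$.*

*Proof.* Let $R=\max_v|r(v)|$ and $H=\max_{v,\ell}|v_\ell|$. Choose $\eta\in(0,1)$ with $\eta(R+2H)\le\varepsilon$, and let $Z$ be a large number fixed below. Denote the seller's message by $m$. The proposal has two kinds of options.

- *Report $w$*, for each buyer type $w$. The allocation is $x(w,m)$, and the buyer pays $p(w)-\eta r(w)$.
- *Bet on $t$*, for each $t\in T$. There is no trade, and the buyer pays $R+Z\big(g(t)-\mathbf 1[m=t]\big)$.

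We treat declining as a report $\bot$ whose allocation, payment and profit $r(\bot)$ are zero. When $m=c\sim g$, the seller's average utility is $(1-\eta)r(w)$ from the report $w$, and it is $R$ from any bet. Since $R\ge r(v)$, the lemma holds whenever the buyer bets.

Let $\gamma$ be the buyer's belief. We distinguish two cases.

*Case 1: $\|\gamma-g\|_1>\eta^2$.* Some $t$ has $\gamma(t)-g(t)>\eta^2/(2|T|)$. The buyer values the bet on $t$ at more than $Z\eta^2/(2|T|)-R$. His utility from reports is bounded uniformly over types and beliefs, and the bound does not depend on $Z$. Fix $Z$ large enough that this bet exceeds the bound. Then every optimal option is a bet.

*Case 2: $\|\gamma-g\|_1\le\eta^2$.* Suppose that the buyer chooses a report $w$, possibly $\bot$. Put $u(w)=v\cdot y(w)-p(w)$. Under $\gamma$, he values each report $w'$ at $u(w')+\eta r(w')$, up to an error of at most $H\eta^2$. Comparing $w$ with the truthful report gives

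$$u(w)+\eta r(w)\ge u(v)+\eta r(v)-2H\eta^2 .$$

By (2.1) we have $u(v)\ge u(w)$, so $r(w)\ge r(v)-2H\eta$. The seller's average utility is therefore at least

$$(1-\eta)\big(r(v)-2H\eta\big)\ge r(v)-\eta(R+2H)\ge r(v)-\varepsilon. \qquad ∎$$

The bets may have large stakes, but they appear only in this deviation. The equilibrium constructed next has none on its path.

### 5.2 Existence of an Equilibrium

**Lemma 5.3.** *The random-offerer game has a perfect Bayesian equilibrium.*

*Proof.* The coin is public, so we may treat its two outcomes separately. Suppose that the seller offers. Take $\varphi$ from Lemma 2.3 and define

$$\kappa(v)=p(v)-\varphi(v)\cdot y(v),\qquad u^*(c)=\mathbb E_v\Big[\max\big\{0,\ \max_\ell\,(\varphi_\ell(v)-c_\ell)\big\}\Big].$$

Lemma 2.3(c) gives $\mathbb E[\kappa(v)]=0$.

*On the path.* Every seller type makes the same proposal. Its messages are the seller types and its options are the buyer types. Option $w$ and message $m$ yield the allocation $x(w,m)$ and the payment $\varphi(w)\cdot x(w,m)+\kappa(w)$. Both parties then report truthfully.

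The buyer's belief is the prior, so option $w$ gives him the expected allocation $y(w)$ at the expected price $p(w)$. By (2.1), truthfulness is optimal for him. A seller of type $c$ who sends $m$ earns $\mathbb E_v[(\varphi(v)-c)\cdot x(v,m)]\le u^*(c)$. By Lemma 2.3(c), equality holds for $m=c$.

*Off the path.* Fix any other proposal. Consider the finite auxiliary game in which a seller of type $c$ first chooses either to exit with payoff $u^*(c)$ or to enter and play this proposal. That game has a sequential equilibrium [KW82]. After the proposal, we use the beliefs and continuation strategies of this equilibrium.

It remains to show that no seller type strictly prefers to enter. Suppose that one does. Then entry has positive probability, and the buyer's belief follows Bayes' rule. Conditional on entry, the buyer's type is independent of the seller's type and message. Since he best responds, his conditional expected allocation and payment satisfy (2.1). Let $\hat x$ denote the resulting allocation. Lemma 2.3(a) gives

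$$\mathbb E[\text{seller's utility}\mid\text{entry}]\le\mathbb E[(\varphi(v)-c)\cdot\hat x\mid\text{entry}]\le\mathbb E[u^*(c)\mid\text{entry}].$$

But every entering type earns at least $u^*(c)$, and one earns strictly more. This is a contradiction. ∎

### 5.3 Putting Everything Together

*Proof of Theorem 5.1.* Existence is Lemma 5.3. Fix any equilibrium, and condition on the seller being the offerer.

Each seller type could publish the proposal of Lemma 5.2 and send her true type. The proposal is the same for all types, so the buyer's type and option are independent of $c$. By (E2) and Lemma 5.2, this deviation earns at least $\Pi_S-\varepsilon$ on average over $v$ and $c$. By (E1), each seller type earns at least her deviation payoff. Letting $\varepsilon\to0$ shows that the seller's expected utility is at least $\Pi_S$.

The buyer can imitate any other type, and he can always decline. So the induced direct mechanism is BIC and IIR for him. By Definition 2.1, the seller's expected utility is also at most $\Pi_S$. The case in which the buyer offers is symmetric.

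The offerer can also imitate any other type, and she can propose no trade. Hence the outcome is BIC and IIR for both parties. All payments pass between them, so the budget is exactly balanced and the GFT equals the sum of their utilities. The responder's expected utility is nonnegative, so Theorem 4.1 gives

$$\mathbb E[\mathrm{GFT}]\ge\tfrac12(\Pi_S+\Pi_B)\ge\mathrm{FB}/e. \qquad ∎$$

Lemma 5.2 does not depend on how the responder formed his belief. This makes the guarantee robust to earlier bargaining.

**Corollary 5.4.** *Suppose that the coin flip is preceded by a finite game of messages and offers, which may end in an agreement between the two parties. Assume that each party has a strategy, independent of her type, that always leads to the coin flip with no payment made. Then every strategy profile that satisfies (E1), and satisfies (E2) after every history, has expected GFT at least $\mathrm{FB}/e$.*

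*Proof.* Let the seller deviate to the strategy that forces the coin flip. If she loses the flip, she declines. If she wins, she uses the proposal of Lemma 5.2 and sends her true type. Nothing that the buyer observes depends on $c$, so she earns at least $(\Pi_S-\varepsilon)/2$ on average. Her equilibrium utility is therefore at least $\Pi_S/2$. Symmetrically, the buyer's is at least $\Pi_B/2$. Add the two bounds and apply Theorem 4.1. ∎

## 6 Multiple Buyers and Sellers

We return to general markets. The task is to share a side's optimal profit among its members without harming their incentives or the budget.

**Theorem 6.1.** *In every market, each allocation rule that attains $\Pi_S$ can be implemented by a mechanism that is BIC, IIR and ex-ante WBB. For the sellers, this mechanism is dominant-strategy truthful and ex-post individually rational. The symmetric statement holds for $\Pi_B$. Running each of the two mechanisms with probability $1/2$ gives expected GFT at least $\mathrm{FB}/e$.*

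*Proof.* Take a mechanism that attains $\Pi_S$, and keep its allocation rule and buyer payments. It is BIC and IIR for the buyers. By Lemma 2.3(c), the selected set $X$ always has virtual surplus $\Phi$.

For a seller $j$, let

$$\Phi_{-j}=\max_{X'\in\mathcal F,\ X'\cap L_j=\emptyset}\ \sum_{\ell\in X'}(\varphi_\ell-c_\ell),$$

computed with the *same* virtual values. Evaluate all quantities at the reported types, and pay seller $j$

$$\sum_{\ell\in X\cap L_j}c_\ell+\Phi-\Phi_{-j}.$$

*Incentives.* Seller $j$'s utility equals the virtual surplus of $X$, evaluated at her true costs, minus $\Phi_{-j}$. The second term does not depend on her report, and truthful reporting maximizes the first. Her truthful utility is $\Phi-\Phi_{-j}\ge0$.

*Budget.* The set $X\setminus L_j$ is feasible, so

$$\Phi_{-j}\ge\Phi-\sum_{\ell\in X\cap L_j}(\varphi_\ell-c_\ell).$$

Seller $j$ therefore receives at most $\sum_{\ell\in X\cap L_j}\varphi_\ell$, and all sellers together receive at most $\sum_{\ell\in X}\varphi_\ell$. By Lemma 2.3(c), the expectation of this sum equals the buyers' expected total payment.

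*Efficiency.* The expected GFT equals $\Pi_S$ plus the buyers' expected utilities, so it is at least $\Pi_S$. The symmetric mechanism obtains at least $\Pi_B$. Theorem 4.1 completes the proof. ∎

This is consistent with the counterexample in [RTZ26]. There, the term corresponding to $\Phi_{-j}$ is the optimal profit of a smaller coalition, which is computed with different virtual values.

## 7 Posted Menus under One-Sided Independence

We now consider one buyer and one seller with $m$ items. Assume that $v(\emptyset)=c(\emptyset)=0$ and that, for disjoint bundles $S$ and $S'$,

$$v(S\cup S')\le v(S)+v(S'),\qquad c(S\cup S')\ge c(S)+c(S').$$

A party has *independent items* if her type is a tuple $t=(t_1,\dots,t_m)$ of independent coordinates and her value or cost for $S$ depends only on $(t_k)_{k\in S}$.

A *posted menu* is a list of bundles with prices, from which the responder picks at most one. Let $M_S$ be the seller's best profit from a posted menu, averaged over her type, where we take the supremum over menus and break ties against her. Define $M_B$ symmetrically.

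**Theorem 7.1.** *If at least one party has independent items, then $\frac12(M_S+M_B)\ge\mathrm{FB}/29$. Hence the random offerer, restricted to posted menus, obtains at least $\mathrm{FB}/29$ in every equilibrium.*

The proof uses no sign or monotonicity assumption, so by symmetry we may assume that the seller has independent items. Write $v_k=v(\{k\})$ and $c_k=c(\{k\})$. For a set $J$ of items, let

$$W(J)=\max_{S\subseteq J}\big(v(S)-c(S)\big),\qquad Y_k=W(\{k\})=(v_k-c_k)^+ .$$

The function $W$ is monotone and subadditive. Once $v$ is fixed, $W(J)$ depends only on $(t_k)_{k\in J}$, and the variables $Y_k$ are independent.

### 7.1 The Core–Tail Decomposition

We choose a separate threshold for each buyer type. This is what allows the buyer's values to be correlated. For fixed $v$, define

$$\mu(v)=\min\big\{z\ge0:\Pr_t[\max_kY_k>z]\le\tfrac12\big\},\qquad \nu(v)=\min\big\{z\ge0:\Pr_t[W([m])>z]\le\tfrac12\big\}.$$

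Then $\mu\le\nu$. Let $\mathrm{Core}=W(\{k:Y_k\le\mu\})$. By subadditivity,

$$W([m])\le\mathrm{Core}+\mu\,|\{k:Y_k>\mu\}|+\sum_k(Y_k-\mu)^+ . \tag{7.1}$$

Independence gives $\frac12\le\prod_k(1-\Pr_t[Y_k>\mu])$, so $\sum_k\Pr_t[Y_k>\mu]\le\ln2$. The middle term of (7.1) therefore has expectation at most $\nu\ln 2$, conditional on $v$.

### 7.2 Approximating the Core via an Entry Fee

We use the following inequality of Talagrand [Tal95, Theorem 3.1.1]. Let $A$ be an event in a product probability space, and let

$$d(t)=\min_{t',t''\in A}\big|\{k:t_k\notin\{t'_k,t''_k\}\}\big| .$$

Then $\Pr[d\ge n]\le2^{-n}\Pr[A]^{-2}$ for every integer $n\ge1$.

**Lemma 7.2.** *For every $v$, we have $\mathbb E_t[\mathrm{Core}]\le5\nu(v)$. Moreover, $\mathbb E_v[\nu(v)]\le2M_B$.*

*Proof.* Let $A=\{t:\mathrm{Core}(t)\le\nu\}$. Since $\mathrm{Core}\le W([m])$, we have $\Pr[A]\ge1/2$.

Given $t$, choose $t',t''\in A$ that attain $d(t)$. Split the items with $Y_k\le\mu$ into three sets: those on which $t$ agrees with $t'$, the remaining ones on which it agrees with $t''$, and at most $d(t)$ others. Each of the first two sets has surplus at most $\nu$, and each item in the third has surplus at most $\mu$. Thus $\mathrm{Core}(t)\le2\nu+\mu\,d(t)$. Talagrand's inequality gives

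$$\mathbb E[d]\le\sum_{n\ge1}\min\{1,\,4\cdot2^{-n}\}=3,$$

which proves the first claim.

For the second, suppose that $\nu>0$, and take a small $\varepsilon>0$. The buyer offers to buy any nonempty bundle $S$ for $v(S)-\nu+\varepsilon$. The seller accepts whenever $W([m])\ge\nu$, which has probability at least $1/2$ by the minimality of $\nu$. Each acceptance earns the buyer $\nu-\varepsilon$. Let $\varepsilon\to0$ and average over $v$. ∎

### 7.3 Approximating the Tail via Item Prices

We use the single-item case of the main inequality of [BWZ26]. For independent, finitely supported real random variables $z$ and $c$,

$$\mathbb E(z-c)^+\le\frac e2\Big(\mathbb E_c\max_p\,(p-c)\Pr[z\ge p]+\mathbb E_z\max_q\,(z-q)\Pr[c\le q]\Big). \tag{7.2}$$

They state it for nonnegative variables. Adding the same constant to $z$ and $c$ removes that restriction.

**Lemma 7.3.** $\sum_k\mathbb E(Y_k-\mu(v))^+\le e\,(M_S+M_B)$.

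*Proof.* Put $z_k=v_k-\mu(v)$. Then $(Y_k-\mu)^+=(z_k-c_k)^+$, and $z_k$ is independent of $c_k$. Let $s_k$ and $b_k$ be the seller's and the buyer's profit terms in (7.2) for the pair $(z_k,c_k)$. Choose optimal prices $p_k(c_k)\ge c_k$ and $q_k(z_k)\le z_k$.

Let $G_k$ be the event that $Y_{k'}\le\mu$ for all $k'\ne k$. Conditional on $v$ and $t_k$, this event has probability at least $1/2$.

*The seller's menu.* She offers at most one item, pricing item $k$ at $p_k-\varepsilon(p_k-c_k)$. No sale loses money. Suppose that $z_k\ge p_k>c_k$ and that $G_k$ holds. Then item $k$ gives the buyer utility above $\mu$, while every other choice gives him at most $\mu$. So he buys item $k$. Letting $\varepsilon\to0$ gives $M_S\ge\frac12\sum_ks_k$.

*The buyer's menu.* He offers to buy at most one item, pricing item $k$ at $q_k+\varepsilon(z_k-q_k)$. No purchase loses money, because $z_k\le v_k$. Suppose that $c_k\le q_k<z_k$ and that $G_k$ holds. Then item $k$ is strictly profitable for the seller. Any other item $k'$ gives her at most $z_{k'}-c_{k'}\le0$. So she sells item $k$, and the buyer earns at least $(1-\varepsilon)(z_k-q_k)$. Letting $\varepsilon\to0$ gives $M_B\ge\frac12\sum_kb_k$.

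Summing (7.2) over the items proves the lemma. ∎

### 7.4 Putting Everything Together

*Proof of Theorem 7.1.* Take expectations in (7.1), and apply Lemmas 7.2 and 7.3. This gives

$$\mathrm{FB}\le2(5+\ln2)\,M_B+e\,(M_S+M_B)\le14.2\,(M_S+M_B),$$

which implies the first claim. The responder's choice from a posted menu does not depend on his beliefs. So in every equilibrium the seller earns at least $M_S$ when she offers, and the buyer earns at least $M_B$ when he offers. The responder's utility is nonnegative, which proves the second claim. ∎

## References

- [BCWWX26] D. Bergemann, Y. Cai, K. Wang, J. Wu, R. Xu. Second-best trade is half efficient in multidimensional markets. arXiv:2611.14489.
- [BCWZ17] J. Brustle, Y. Cai, F. Wu, M. Zhao. Approximating gains from trade in two-sided markets via simple mechanisms. EC 2017.
- [BH11] X. Bei, Z. Huang. Bayesian incentive compatibility via fractional assignments. SODA 2011.
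- [BLWZ26] X. Bei, B. Li, W. Wu, S. Zhou. Second-best gains from trade in matching markets. arXiv:2609.18724.
- [BRTW26] M. Babaioff, A. Rubinstein, X. Tan, K. Wang. Approximating gains-from-trade in matching markets. 2026.
- [BWZ26] X. Bei, W. Wu, S. Zhou. The power of simple mechanisms: a tight $e$-approximation for gains from trade in matching markets. arXiv:2609.37997.
- [CDW21] Y. Cai, N. Devanur, S. M. Weinberg. A duality-based unified approach to Bayesian mechanism design. SIAM J. Comput., 2021.
- [CGMZ21] Y. Cai, K. Goldner, S. Ma, M. Zhao. On multi-dimensional gains from trade maximization. SODA 2021.
- [CHK07] S. Chawla, J. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.
- [DMSW22] Y. Deng, J. Mao, B. Sivan, K. Wang. Approximately efficient bilateral trade. STOC 2022.
- [Fei22] Y. Fei. Improved approximation to first-best gains-from-trade. WINE 2022.
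- [HKM11] J. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. SODA 2011.
- [HN19] S. Hart, N. Nisan. Selling multiple correlated goods: revenue maximization and menu-size complexity. J. Econ. Theory, 2019.
- [Jo26] S. Jo. Tighter bounds for the random-offerer mechanism in bilateral trade. arXiv:2607.13959.
- [KW82] D. Kreps, R. Wilson. Sequential equilibria. Econometrica, 1982.
- [LQRW26] Z. Liu, Y. Qin, Z. Ren, Z. Wang. Second-best bilateral trade is 1/2 efficient. arXiv:2606.03849.
- [LQW26] Z. Liu, Y. Qin, Z. Wang. From bilateral trade to matching markets: sharp gains from trade. arXiv:2609.30702.
- [MS83] R. Myerson, M. Satterthwaite. Efficient mechanisms for bilateral trading. J. Econ. Theory, 1983.
- [MT90] E. Maskin, J. Tirole. The principal-agent relationship with an informed principal: the case of private values. Econometrica, 1990.
- [Mye83] R. Myerson. Mechanism design by an informed principal. Econometrica, 1983.
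- [MyT14] T. Mylovanov, T. Tröger. Mechanism design by an informed principal: private values with transferable utility. Rev. Econ. Stud., 2014.
- [Pes22] M. Pęski. Bargaining with mechanisms. Amer. Econ. Rev., 2022.
- [RTZ26] A. Rubinstein, X. Tan, Z. Zhou. Approximately efficient multidimensional bilateral trade. arXiv, September 2026.
- [RW18] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. ACM Trans. Econ. Comput., 2018.
- [Tal95] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. Publ. Math. IHÉS, 1995.
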